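\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\renewcommand{\theMainTheorem}{\Alph{MainTheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bq}{\dot B^{-1+3/q}_{q,\infty}}
\newcommand{\tn}[2]{|\!|\!|#1|\!|\!|_{#2}}

\title[Type-I bounds for one velocity component]{On Type-I bounds for one velocity component of the Navier-Stokes equations and applications to the singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
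The singular set of a Navier-Stokes solution at its first blow-up time is known to be finite under several scale-invariant bounds on the whole velocity field. Popkin \cite{Popkin} treated bounds in Besov spaces. We show that a bound on a \emph{single component}, of any size, can replace a bound on all three.

Suppose that one component stays bounded by $M$ in the critical space $\Bq(\R^3)$, with $q$ close to $1$. Then every singularity of the full solution is of Type I, and the number of singular points is bounded by a polynomial in $M$. There are no singular points if $M$ is below an absolute constant, so this is a one-component regularity criterion that is $L^\infty$ in time and has no logarithmic loss. If one component is merely bounded in $L^{3,\infty}(\R^3)$, we show that the scaled energies grow more slowly than any power and that the singular set has box-counting dimension zero. The main tool is a virial identity in which every error term carries the controlled component.
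\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the incompressible Navier-Stokes equations in $\R^3$,
\begin{equation}\label{NSE}\tag{NSE}
\partial_t u-\Delta u+(u\cdot\nabla)u+\nabla\pi=0,\qquad \operatorname{div}u=0 .
\end{equation}
They are invariant under the rescaling
\begin{equation}\label{scaling}
u_\lambda(x,t)=\lambda u(\lambda x,\lambda^2t),\qquad \pi_\lambda(x,t)=\lambda^2\pi(\lambda x,\lambda^2t),
\end{equation}
and a quantity that this rescaling leaves unchanged is called critical. The basic examples are the scaled energies
\[
\frac1r\int_{B_r(x)}|u(y,t)|^2\,dy\qquad\text{and}\qquad \frac1r\int_{Q_r(x,t)}|\nabla u|^2 .
\]
A singularity near which they stay bounded is of Type I (see \cite{AB}). Any other singularity is of Type II.

The energy inequality is supercritical, and it only shows that the singular set has zero one-dimensional Hausdorff measure \cite{CKN}. The paper \cite{Popkin} asks what more can be said about the singular set under a scale-invariant bound. The answers given there and in earlier work assume such a bound for the whole velocity. A separate line of research, going back to \cite{NP}, seeks to control a solution through one velocity component. The two lines meet in the following questions.
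\begin{enumerate}
\item[\textbf{(Q1)}] If one component obeys a critical bound, uniformly in time and of any size, must every singularity be of Type I? Does a small bound prevent blow-up?
\item[\textbf{(Q2)}] How large can the singular set be under such a bound?
\end{enumerate}

\subsection{Statement of results}
In both theorems, $u$ is a Leray-Hopf solution on $\R^3\times(-1,\infty)$ that first loses smoothness at time $0$. We write $\sigma(0)$ for its singular set at that time, and $e$ is a fixed unit vector. The first theorem answers \textbf{(Q1)} and \textbf{(Q2)} at the lower end of the critical Besov scale.

\begin{MainTheorem}\label{thmA}
There are absolute constants $q_0>1$ and $C,c>0$ with the following property. Let $1\le q\le q_0$ and suppose that
\begin{equation}\label{hypA}
\sup_{-1<t<0}\|u(\cdot,t)\cdot e\|_{\Bq(\R^3)}\le M .
\end{equation}
Then:
\begin{enumerate}
\item[(a)] every singular point is of Type I, and more precisely
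\[
\limsup_{r\downarrow0,\ t\uparrow0}\ \sup_{x\in\R^3}\ \frac1r\Big(\int_{B_r(x)}|u(y,t)|^2dy+\int_{Q_r(x,t)}|\nabla u|^2\Big)\le C(1+M)^C;
\]
\item[(b)] the singular set is finite, with $\#\sigma(0)\le CM^3(1+M)^C$;
\item[(c)] $M\ge c$. That is, a solution with one component smaller than $c$ in this norm cannot blow up.
\end{enumerate}
\end{MainTheorem}

Hypothesis \eqref{hypA} holds if $\nabla^2(u\cdot e)\in L^\infty_tL^1_x$. By the characterisation of Besov spaces through second differences, it also holds with $q=q_0$ if
\[
|\nabla^k(u\cdot e)(x,t)|\lesssim(|x|+\sqrt{-t})^{-1-k}\qquad\text{for }k=0,2 .
\]
So a blow-up that has the self-similar rate in this sense in one component cannot be of Type II.

The second theorem needs no derivatives. It applies to $L^3$, to $\dot H^{1/2}$ and to $\Bq$ for every $q<3$, since these spaces embed in $L^{3,\infty}$.

\begin{MainTheorem}\label{thmB}
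Suppose that
\begin{equation}\label{hypB}
\sup_{-1<t<0}\|u(\cdot,t)\cdot e\|_{L^{3,\infty}(\R^3)}\le M .
\end{equation}
Then:
\begin{enumerate}
\item[(a)] for every $\epsilon>0$ there is a constant $C_{\epsilon,u}$ such that, for all $x\in\R^3$, $-\frac34\le t<0$ and $0<r\le\frac1{100}$,
\[
\frac1r\Big(\int_{B_r(x)}|u(y,t)|^2dy+\int_{Q_r(x,t)}|\nabla u|^2\Big)\le C_{\epsilon,u}\,r^{-\epsilon};
\]
\item[(b)] $\sigma(0)$ has upper box-counting dimension zero.
\end{enumerate}
\end{MainTheorem}

In particular, if the scaled energies blow up at a power rate, then \emph{every} component of the velocity is unbounded in $L^{3,\infty}$.

We do not settle \textbf{(Q1)} in $\dot H^{1/2}$ or $L^3$. The exponent $q_0$ that our proof produces is close to $1$, and in the larger spaces we prove only Theorem \ref{thmB}. We also do not exclude the Type-I singularities that Theorem \ref{thmA} allows for large $M$.

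\subsection{Comparison with previous literature}

\subsubsection{The singular set and \textbf{(Q2)}}
Choe, Wolf and Yang \cite{CWY} proved that $\sigma(0)$ is finite when $u\in L^\infty_tL^{3,\infty}_x$. Barker and Prange \cite{BP} made the count quantitative. Barker \cite{Barker} obtained the bound $CM^{20}$ from a bound $M$ along a sequence of times. Popkin \cite{Popkin} used a Calder\'on splitting to reach $\dot B^s_{q,\infty}$ with $q>3$ and $-1+\frac3q\le s<0$, with the bound $CM^{6q-9}$.

These proofs first convert the hypothesis into a bound on scaled energies, and that conversion uses all three components. Under \eqref{hypA} or \eqref{hypB}, two components are controlled by the energy inequality alone, and recovering the scaled energies is the main difficulty. Unlike \cite{Barker,Popkin}, we need our hypothesis at all times and not only along a sequence.

\subsubsection{One-component criteria and \textbf{(Q1)}}
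Let $e=e_3$. Regularity under conditions on $u_3$ that are stronger than critical was proved in \cite{NP,KZ,CT,ZP}, among other works. Chae and Wolf \cite{CW} reached $u_3\in L^p_tL^q_x$ with $\frac2p+\frac3q<1$. Wang, Wu and Zhang \cite{WWZ} reached the critical line in the Lorentz class $L^{p,1}_tL^q_x$, $3<q<\infty$.

In Sobolev spaces, the critical condition $u_3\in L^p_t\dot H^{1/2+2/p}_x$ is sufficient for $2\le p<\infty$ \cite{CZ,CZZ,HLLZ}; see \cite{LYZ} for a recent extension to Besov spaces. All these conditions have $p<\infty$, so the norm is small on short time intervals.

For $p=\infty$, Chemin, Gallagher and Zhang \cite{CGZ} showed that $\|u_3\|_{\dot H^{1/2}}$ cannot decay faster than a negative power of a logarithm at a blow-up time. They also gave a smallness criterion in a logarithmically modified anisotropic space. Wang and Zhang \cite{WZ} allow $u_3$ to be large in a critical Besov space, but they assume a critical bound on the other two components.

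We know of no earlier result that derives Type-I bounds from a large critical $L^\infty_t$ bound on one component. We also know of no earlier smallness criterion for one component in $L^\infty_t$ of an isotropic critical Besov space.

\subsubsection{The method}
Following \cite{CW}, we measure energy in thin horizontal slabs, using a one-dimensional backward heat kernel. The flux through a slab contains $u_3$ as a factor. The standard estimate of this flux is linear in the energy, so it lets the energy grow like a power of $1/r$ that depends on $M$. To do better, we show that the energy in a slab cannot concentrate horizontally.

The reason is as follows. A strong and nearly horizontal eddy has low pressure at its centre. Unless the eddy continues vertically, that pressure accelerates $u_3$. So the eddy must be a long column. Lemma \ref{virial} expresses this through a test field that is built from a convex function of the horizontal variables and sees only $u_3$ in its linear terms. The use of a convex test function goes back to Seregin and \v Sver\'ak \cite{SS}, who combined $|x|$ with a lower bound on the pressure.

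Comparing the column with a thicker slab gives Theorem \ref{thmB}. For Theorem \ref{thmA} we follow the column until $u_3$ is negligible. There we apply a one-component $\epsilon$-regularity criterion, which shows that no eddy is present. Criteria of this kind were obtained by compactness in \cite{KRZ,WZ}. We need constants that are polynomial in the scaled energy, and Proposition \ref{epsreg} provides them.

\section{Preliminaries}

\subsection{General notation}
After a rotation we take $e=e_3$, and we write $x=(x_h,x_3)$ and $u=(u_h,u_3)$. The notation $X\lesssim Y$ means $X\le CY$ with $C$ absolute, unless another dependence is indicated. We set $Q_r(x,t)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0,0)$.

A \textbf{classical solution} on a time interval $I$ is a solution $u\in\bigcap_kC(I;H^k(\R^3))$ of \eqref{NSE}, with pressure $\pi=R_iR_j(u_iu_j)$. The solution in Theorems \ref{thmA} and \ref{thmB} is classical on $(-1,0)$. A point $x$ belongs to $\sigma(0)$ if $u$ is unbounded in every $Q_r(x,0)$. It is well known that $\sigma(0)\ne\emptyset$ at a first blow-up time.

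For $0<r\le H\le\infty$, define the flat box and its scaled energy by
\begin{gather*}
S_{r,H}(x)=\{y:\ |y_h-x_h|<H,\ |y_3-x_3|<r\},\\
\cP(r,H,t)=\sup_{x}\frac1r\Big(\int_{S_{r,H}(x)}|u(y,t)|^2dy+\int_{t-r^2}^t\int_{S_{r,H}(x)}|\nabla u|^2\Big).
\end{gather*}
This quantity is critical and nondecreasing in $H$, and $B_r(x)\subset S_{r,r}(x)$. By the trace theorem, $\cP(r,\infty,t)$ is bounded for small $r$ on compact time intervals inside the classical range.

Given $H\in[1,\infty]$ and a time interval $J$ of length at most $1$, we write
\[
\tn{f}{m}=\sup_x\|f\|_{L^m(S_{1,H}(x)\times J)} .
\]
Spatial convolution with an integrable kernel is bounded in this norm.

\subsection{Besov spaces}
We refer to \cite{BCD} for the definition of Besov spaces and for Bernstein's inequalities. The spaces $\Bq$ increase with $q$, and they embed in $L^{3,\infty}$ for $q<3$.

\begin{Lemma}\label{besov}
Let $0<\gamma\le\frac14$ and $q=1/(1-\gamma)$. Let $f\in L^2$ satisfy $\|f\|_{\Bq}\le M$. Let $K,\ell\ge1$ and $0<\vartheta\le1$. With constants depending on $\gamma$:
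\begin{enumerate}
\item[(a)] $\sum_{i\in\mathbb Z,\,|i|\le\ell}\|f\|_{L^2(S_{1,K}(ie_3))}\lesssim MK\ell^\gamma$;
\item[(b)] $\vartheta^{-1}\int_{S_{\vartheta,K}(x)}f^2\lesssim M^2K^2\vartheta^{-2\gamma}$;
\item[(c)] if $k\in\{1,3\}$ and $g\in C_c^\infty(\R)$ satisfies $\|g\|_{L^1}\lesssim1$ and $\|g^{(k)}\|_{L^1}\lesssim\vartheta^{-k}$, then
\[
\Big|\int f(x)F(x_h)g^{(k)}(x_3)\,dx\Big|\lesssim M\|F\|_{L^{1/\gamma}(\R^2)}\vartheta^{1-k-2\gamma}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $f_j=\dot\Delta_jf$. Bernstein's inequality in mixed norms gives
\begin{equation}\label{bern}
\|\partial_3^kf_j\|_{L^a_{x_3}L^b_{x_h}}\lesssim M2^{j(k+1-1/a-2/b)}\qquad(a,b\ge q).
\end{equation}

(a) Let $I_i=(i-1,i+1)$. For $j\le0$ put $\alpha(x_3)=\|f_j\|_{L^\infty_{x_h}}$. Then $\sup_{I_i}\alpha\lesssim\|\alpha\|_{W^{1,q}(I_i)}$, and by \eqref{bern} the $\ell^q$ norm of this sequence in $i$ is $\lesssim M2^{j\gamma}$.

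For $j>0$ put $\alpha(x_3)=\|f_j\|_{L^2_{x_h}}$. Then
\[
\|\alpha\|_{L^2(I_i)}\lesssim2^{j(1/q-1/2)}\big(\|\alpha\|_{L^q(I_i)}+2^{-j}\|\alpha'\|_{L^q(I_i)}\big),
\]
and the $\ell^q$ norm is $\lesssim M2^{-j/2}$. Summing in $j$, the sequence $\|f\|_{L^2(S_{1,K}(ie_3))}$ has $\ell^q$ norm $\lesssim MK$. Now apply H\"older's inequality in $i$.

(b) Use \eqref{bern} with $(a,b)=(\infty,\infty)$ for $2^j\le1$, with $(\infty,2)$ for $1<2^j\le1/\vartheta$, and with $(2,2)$ for $2^j>1/\vartheta$. This gives the bound $M^2K^2\log^2(2/\vartheta)$.

(c) Use \eqref{bern} with $(a,b)=(\infty,q)$, placing the $k$ derivatives either on $f_j$ or on $g$. The contribution of $f_j$ is at most $CM\|F\|_{L^{1/\gamma}}2^{j(2\gamma-1)}\min(2^{jk},\vartheta^{-k})$. Sum over $j\in\mathbb Z$.
\end{proof}

\subsection{The pressure and the local energy}

\begin{Lemma}\label{pressure}
Let $u$ be classical on $J$, where $|J|\le1$. Suppose that for all $t\in J$, $x\in\R^3$ and $R\ge1$,
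\[
\int_{S_{1,H}(x)}|u|^2\le P,\qquad \int_{B_R(x)}|u|^2\le PR^2 .
\]
Then for $\frac43\le m\le\frac53$ and $\Lambda\ge1$,
\[
\tn{\pi}{m}\lesssim\Lambda^3\tn{u}{2m}^2+\Lambda^{-1/4}P .
\]
\end{Lemma}

\begin{proof}
Truncate the kernel of $R_iR_j$ at distance $\Lambda$. The near part is bounded on $L^m$, uniformly in $\Lambda$. On a given box it depends only on the values of $u$ in $O(\Lambda^3)$ translates of that box.

The far part is bounded by $C\sum_RR^{-3}\mathbf 1_{B_{2R}}*|u|^2$, where $R$ runs over $\Lambda,2\Lambda,4\Lambda,\dots$. Each term has $\tn{\cdot}{1}\lesssim P$ and supremum $\lesssim P/R$. Hence it has $\tn{\cdot}{m}\lesssim R^{-1/4}P$.
\end{proof}

\begin{Lemma}\label{localenergy}
Let $E\ge1$ and let $u$ be classical on a compact interval $J$ with $|J|\le1$. If $\int_{B_R(x)}|u|^2\le ER^2$ for all $t\in J$, $x\in\R^3$ and $R\ge1$, then
\[
\sup_x\int_J\int_{B_2(x)}\big(|\nabla u|^2+|u|^3+|\pi|^{3/2}\big)\lesssim E^3 .
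\]
\end{Lemma}

\begin{proof}
Take $H=1$ and set $D=\tn{\nabla u}{2}^2<\infty$. By interpolation, $\tn{u}{3}^3\lesssim E^{3/4}(D+E)^{3/4}$. By Lemma \ref{pressure}, $\tn{\pi}{3/2}\lesssim\tn{u}{3}^2+E$. The local energy identity with a time-independent cut-off then gives $D\lesssim E+E^{3/4}(D+E)^{3/4}$. Hence $D\lesssim E^3$, and the other two bounds follow.
\end{proof}

\subsection{Known regularity results}
We use the interior regularity of bounded solutions, which goes back to Serrin \cite{Serrin}: if $|u|\le1$ on $Q_1$, then $|\nabla^ku|\le C_k$ on $Q_{1/2}$. We also use the following case of a theorem of Kang, Miura and Tsai.

\begin{Theorem}[{\cite[Theorem 3.1]{KMT}}]\label{KMT}
There are absolute constants $\epsilon_*,c,C>0$ with the following property. Let $(v,\pi)$ be a suitable weak solution on $B_2\times(0,T)$ that attains the initial value $v_0$ in $L^2(B_2)$. Suppose that
\[
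\sup_{0<r\le1}\frac1r\int_{B_r}|v_0|^2\le\epsilon_*,\qquad \|v\|^2_{L^\infty_tL^2_x}+\|\nabla v\|^2_{L^2_{t,x}}+\|\pi\|_{L^{3/2}_{t,x}}\le\mathcal M .
\]
Then $|v(0,t)|\le Ct^{-1/2}$ for $0<t\le\min\{T,\,c/(1+\mathcal M^{18})\}$.
\end{Theorem}

\section{A one-component $\epsilon$-regularity criterion with polynomial constants}

\begin{Proposition}\label{epsreg}
There are absolute constants $E_*,C_*\ge1$ with the following property. Let $E\ge E_*$ and let $u$ be classical on $[-1,0]$. Suppose that
\begin{equation}\label{morrey}
\int_{B_R(x)}|u(y,t)|^2dy\le E\max(R,R^2)\qquad\text{for all }x,\ t\text{ and }R\ge E^{-C_*},
\end{equation}
and that
\[
\int_{-1}^0\int_{B_{E^{C_*}}(0)}|u_3|\le E^{-C_*}.
\]
Then $|u(0,0)|\le E^{C_*}$.
\end{Proposition}

\begin{proof}
By \eqref{morrey}, Lemma \ref{localenergy} applies after rescaling at every scale in $[E^{-C_*},1]$.

\smallskip\noindent
\textbf{Step 1: smoothing from $H^1$ bounds.} Let $X\ge1$ and $\rho\le1$. Suppose that
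\[
\rho\int_{B_\rho(x)}|\nabla u(t')|^2+\rho^{-1}\int_{B_\rho(x)}|u(t')|^2\le X .
\]
Sobolev's inequality gives $d^{-1}\int_{B_d(x)}|u(t')|^2\lesssim Xd/\rho$ for $d\le\rho$. So Theorem \ref{KMT} applies at the scale $d=c\rho/X$, with $\mathcal M\lesssim E^3$, provided that $d\ge E^{-C_*}$. For large $E$ it gives
\begin{equation}\label{smoothing}
|u(x,t)|\le C(t-t')^{-1/2}\qquad\text{if }0<t-t'\le E^{-55}X^{-2}\rho^2 .
\end{equation}

\smallskip\noindent
\textbf{Step 2: an $H^1$ bound that does not depend on the supremum.} Let $U\ge E^3$. Consider a smooth solution on $\overline{Q_1}$ satisfying
\[
\|u\|^2_{L^\infty_tL^2_x}+\|\nabla u\|^2_{L^2}+\|\pi\|^{3/2}_{L^{3/2}}\lesssim E^3,\qquad |u|\le U,\qquad\int_{Q_1}|u_3|\le U^{-109}.
\]
We claim that
\begin{equation}\label{H1}
\|u(\cdot,0)\|^2_{H^1(B_{1/32})}\le E^{C_1},
\end{equation}
where $C_1$ is absolute. In particular the bound is independent of $U$.

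Interior regularity at the scale $1/U$ gives $|\nabla^ku|\lesssim U^{k+1}$ on $Q_{3/4}$ for $k=1,2$. Let $\eta_d$ be a spatial mollifier at scale $d$. By the equation, $\nabla u*\eta_d$ changes by at most $Cd^{-5}U^2\tau^{1/3}$ over a time $\tau$. Averaging over such a time interval, we find on $Q_{1/2}$ that
\[
|\nabla u_3|\lesssim dU^3+d^{-5}U^2\tau^{1/3}+d^{-4}\tau^{-1}\int_{Q_1}|u_3| .
\]
The choice $d=U^{-5}$, $\tau=U^{-87}$ gives $|\nabla u_3|\lesssim U^{-2}$ on $Q_{1/2}$.

The rest follows the treatment of the case $u_3\equiv0$ in the appendix of \cite{WZ}. Suppose that a scalar or vector function $f$ satisfies
\[
|\partial_tf+u\cdot\nabla f-\Delta f|\le V(1+|f|)\quad\text{on }Q_\rho,\qquad \tfrac18\le\rho\le1,
\]
where $u$ and $V$ are bounded by $A\ge1$ in $L^\infty_tL^2_x(Q_\rho)$. Test with $f\chi^8$, where $\chi$ is a cut-off, and use $\operatorname{div}u=0$ together with
\[
\int(V+|u|)|f|^2\chi^7\,dx\lesssim A\|f\chi^2\|_{L^2}^{1/2}\|f\chi^4\|_{L^6}^{3/2}.
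\]
This gives
\begin{equation}\label{linear}
\|f\|_{L^\infty_tL^2_x(Q_{\rho/2})}\lesssim A^2\big(1+\|f\|_{L^2(Q_\rho)}\big).
\end{equation}

Let $\omega=\operatorname{curl}u$. The source term in the equation for $\omega_3$ is $\omega\cdot\nabla u_3$, which is $O(1)$ on $Q_{1/2}$. So \eqref{linear} bounds $\omega_3$ by a fixed power of $E$ in $L^\infty_tL^2_x(Q_{1/4})$. On each horizontal plane, $u_h$ has curl $\omega_3$ and divergence $-\partial_3u_3$. The planar div-curl estimate, integrated in $x_3$, therefore bounds $\nabla_hu_h$ by a fixed power of $E$ in $L^\infty_tL^2_x(Q_{1/8})$.

Next, $|\partial_3u|\lesssim1+|\omega|$ on $Q_{1/2}$, and so
\[
|\omega\cdot\nabla u|\le|\omega_h||\nabla_hu|+|\omega_3||\partial_3u|\lesssim(1+|\nabla_hu_h|)(1+|\omega|).
\]
Applying \eqref{linear} to $\omega$, and then the three-dimensional div-curl estimate, proves \eqref{H1}.

\smallskip\noindent
\textbf{Step 3: a continuity argument in a shrinking ball.} Set $U=E^{2C_1+60}$, and define $C_*$ by $E^{C_*}=U^{126}$. Every scale used below is at least $U^{-6}\ge E^{-C_*}$. By Lemma \ref{localenergy} there is $t_0\in(-1,-\frac12)$ with
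\[
\|u(t_0)\|^2_{H^1(B_{2U+1})}\le E^4U^3 .
\]
Write $s=\sqrt{t-t_0}$. We claim that
\begin{equation}\label{boot}
s\,|u(x,t)|<U\qquad\text{whenever }t_0\le t\le0\text{ and }|x|\le2U-Us .
\end{equation}
At $(x,t)=(0,0)$ this gives the proposition.

Suppose that \eqref{boot} fails, and let $(x,t)$ be a point of equality with $t$ minimal. If $s\le U^{-4}$, apply \eqref{smoothing} with $t'=t_0$, $\rho=1$ and $X=E^4U^3$. It gives $s|u(x,t)|\le C<U$, a contradiction.

If $s>U^{-4}$, put $t'=t-s^2/U$. For $(y,t'')\in Q_{s/2}(x,t')$ we have
\[
\frac{s}{\sqrt2}\le\sqrt{t''-t_0}\le s\Big(1-\frac1{2U}\Big),\qquad |y|\le2U-Us+\frac s2\le2U-U\sqrt{t''-t_0}.
\]
By the minimality of $t$, we get $|u|\le\sqrt2\,U/s$ on this cylinder. Moreover $(2/s)^4E^{-C_*}\le U^{-109}$. So Step 2 applies after rescaling the cylinder to $Q_1$.

By \eqref{H1}, the hypothesis of Step 1 holds at time $t'$ with $\rho=s/64$ and $X=E^{C_1+1}$. Our choice of $U$ ensures that $s^2/U\le E^{-55}X^{-2}\rho^2$. Hence \eqref{smoothing} gives $s|u(x,t)|\le C\sqrt U<U$, which is again a contradiction.
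\end{proof}

\begin{Corollary}\label{count}
Let $E\ge E_*$ and $r>0$. Let $u$ be classical on $[t-2r^2,t)$, with $\|u_3\|_{L^{3,\infty}}\le M$ on this interval. Suppose that, at these times,
\[
\int_{B_R(x)}|u|^2\le E\max(R,R^2/r)\qquad\text{for all }x\text{ and }R\ge E^{-C_*}r .
\]
Consider any family of points whose mutual distances are at least $4E^{C_*}r$. Then all but at most $CM^3E^{9C_*}$ points $x$ of the family satisfy $|u|\le E^{C_*}/r$ on $Q_r(x,t)$.
\end{Corollary}

\begin{proof}
Rescale so that $r=1$. If $\int_{t-2}^t\int_{B_{2E^{C_*}}(x)}|u_3|\le E^{-C_*}$, then Proposition \ref{epsreg} applies at every point of $Q_1(x,t)$. Suppose that this condition fails at $n$ points of the family. The corresponding balls are disjoint, and $\int_\Omega|u_3|\lesssim M|\Omega|^{2/3}$ for every measurable set $\Omega$. Thus $nE^{-C_*}\lesssim M(nE^{3C_*})^{2/3}$.
\end{proof}

\section{Energy in flat boxes}

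\subsection{The virial estimate}
The next lemma compares the energy in a box with the energy at a different height on the same vertical line. Its error terms grow only like the square root of the energy bound.

\begin{Lemma}\label{virial}
Let $0<\vartheta,\tau\le1$, $K,\ell\ge2$, $P,M\ge1$ and $|h|\le\ell$. Let $u$ be classical on $[-\tau,0]$, and suppose that $\vartheta^{-1}\int_{S_{\vartheta,K}(x)}|u|^2\le P$ for all $x$ and $t$. Then
\[
\cA:=\frac1{\tau\vartheta}\int_{-\tau}^0\int_{S_{\vartheta,1}(0)}|u|^2\ \lesssim\ \frac PK+\frac1\tau\int_{-\tau}^0\int_{S_{2,2K}(he_3)}|u|^2+\cR
\]
in each of the following cases.
\begin{enumerate}
\item[(i)] $\vartheta=1$ and $\sup_t\|u_3\|_{L^{3,\infty}}\le M$. Here $\cR=M^2K^3\ell\,(\tau^{-1}+\sqrt P)$.
\item[(ii)] $\sup_t\|u_3\|_{\Bq}\le M$, with $q$ and $\gamma$ as in Lemma \ref{besov}. Here the constant depends on $\gamma$, and
\[
\cR=M^2K^3\Big(\frac{\ell}{\vartheta^2}\Big)^{\gamma}\Big(\frac1\tau+\frac1{\vartheta^2}+\frac{\sqrt P}{\vartheta}\Big).
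\]
\end{enumerate}
\end{Lemma}

\begin{proof}
\textbf{Step 1: the test field.} Let $\zeta\in C_c^\infty(\R^2;[0,1])$ equal $1$ on the unit disc and vanish outside the disc of radius $2$. Put
\[
F(x_h)=\sqrt{1+|x_h|^2}\ \zeta(x_h/K).
\]
Then $|F|\lesssim K$ and $|\nabla^kF|\lesssim1$ for $1\le k\le4$. Since $\sqrt{1+|x_h|^2}$ is strictly convex,
\begin{equation}\label{convex}
\nabla^2F\ge\Big(c\,\mathbf 1_{|x_h|\le1}-\frac CK\mathbf 1_{|x_h|\le2K}\Big)\mathrm{Id}.
\end{equation}

Fix a smooth $g_0\ge0$ of integral $1$, supported in $(-2,2)$, with $g_0\ge\frac14$ on $[-1,1]$. Set
\[
g_1(x_3)=\vartheta^{-1}g_0(x_3/\vartheta),\qquad g_2(x_3)=g_0(x_3-h),\qquad g=g_1-g_2,\qquad G(x_3)=\int_{-\infty}^{x_3}g .
\]
Then $|G|\le1$, and $G$ vanishes for $|x_3|\ge\ell+2$. With $\Theta=F(x_h)G(x_3)$, define
\[
\varphi=\nabla\partial_3\Theta-e_3\Delta\Theta=\big(g\nabla F,\ -G\Delta F\big).
\]
This field is smooth, compactly supported and divergence-free. Since $\operatorname{div}u=0$,
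\[
\int u\cdot\varphi=-\int u_3\Delta\Theta,\qquad\int u\cdot\Delta\varphi=-\int u_3\Delta^2\Theta .
\]
Testing \eqref{NSE} with $\varphi$ therefore gives
\begin{equation}\label{identity}
\begin{split}
\int g\,\nabla^2F(u_h,u_h)={}&-\frac d{dt}\int u_3\Delta\Theta+\int u_3\Delta^2\Theta\\
&-\int u_3\,u_h\cdot\big(g'\nabla F-G\nabla\Delta F\big)+\int u_3^2\,g\Delta F .
\end{split}
\end{equation}

Average \eqref{identity} over $(-\tau,0)$ and apply \eqref{convex} to the part containing $g_1$. This bounds the contribution of $u_h$ to $\cA$ by three things: $CP/K$, the term containing $g_2$, and the averaged right-hand side of \eqref{identity}. It remains to bound that right-hand side, and the contribution of $u_3$ to $\cA$, by $C\cR$.

\smallskip\noindent
\textbf{Step 2: the error terms.} We have
\[
\Delta\Theta=G\Delta F+g'F,\qquad\Delta^2\Theta=G\Delta^2F+2g'\Delta F+g'''F .
\]
The support of $\Theta$ is covered by $O(\ell)$ boxes $S=S_{1,2K}(ie_3)$, and $\|u\|_{L^2(S)}\lesssim\sqrt P$ on each.

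In case (i), each box satisfies $\|u_3\|_{L^1(S)}\lesssim MK^{4/3}$ and $\|u_3\|_{L^2(S)}\lesssim MK^{1/3}$. Also $|\Delta\Theta|+|\Delta^2\Theta|\lesssim K$. Summing over the boxes gives the stated bound.

In case (ii), Lemma \ref{besov} (a) and (c) give
\[
\Big|\int u_3\Delta\Theta\Big|\lesssim MK^2(\ell^\gamma+\vartheta^{-2\gamma}),\qquad
\Big|\int u_3\Delta^2\Theta\Big|\lesssim MK^2(\ell^\gamma+\vartheta^{-2-2\gamma}).
\]
Parts (a) and (b), with the Cauchy-Schwarz inequality, give
\[
\int_{|x_h|\le2K}|u_3||u|\big(|G|+|g'|\big)\lesssim MK\sqrt P\,(\ell^\gamma+\vartheta^{-1-\gamma}),\qquad
\int_{|x_h|\le2K}u_3^2(g_1+g_2)\lesssim M^2K^2\vartheta^{-2\gamma}.
\]
The time derivative in \eqref{identity} contributes the first of these four bounds divided by $\tau$. All the terms are $\lesssim\cR$.
\end{proof}

\subsection{The energy inequality}
For $\rho\le H\le\infty$, define the critical quantity
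\[
\cJ(\rho,H,t)=\sup_x\int_{t-\rho^2}^t\int_{S_{\rho,H}(x)}\bigg[\frac{|u|^2}{\rho H^2}+\big(|u|^2+|\pi|\big)\Big(\frac{|u_3|}{\rho^2}+\frac{|u|}{\rho H}\Big)\bigg].
\]
The terms containing $1/H$ are absent when $H=\infty$.

\begin{Lemma}\label{planar}
Let $r\le\rho_1\le H/4$ and let $u$ be classical on $[t-16\rho_1^2,t]$. Then
\[
\cP(r,H,t)\lesssim\sup_x\frac1{\rho_1^3}\int_{t-2\rho_1^2}^t\int_{S_{\rho_1,H}(x)}|u|^2+\sum_\rho\cJ(\rho,H,t),
\]
where $\rho$ runs over the numbers $2^kr\le4\rho_1$ with $k\ge0$.
\end{Lemma}

\begin{proof}
Fix $x$. Use the local energy identity with the weight $\chi(y_h)\Phi(y_3,s)$, where
\[
\chi=\zeta\Big(\frac{y_h-x_h}H\Big),\qquad \Phi=\frac1a\exp\Big(-\frac{(y_3-x_3)^2}{4a^2}\Big),\qquad a^2=r^2+t-s .
\]
We take $\chi=1$ if $H=\infty$. Since $(\partial_s+\partial_3^2)\Phi=0$, the integrand on the right of the identity is
\[
|u|^2\Phi\Delta\chi+(|u|^2+2\pi)\big(u_3\chi\,\partial_3\Phi+\Phi\,u_h\cdot\nabla\chi\big).
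\]
On $S_{r,H}(x)\times(t-r^2,t)$ the weight is $\gtrsim1/r$. When $a$ is comparable to $\rho$,
\[
\Phi+\rho|\partial_3\Phi|\lesssim\rho^{-1}e^{-|y_3-x_3|/\rho}.
\]
Integrate from a time $s_0\in(t-2\rho_1^2,t-\rho_1^2)$ to $t$, and average over $s_0$. Split the time integral dyadically in $a$, and cover space by translates of $S_{\rho,H}$.
\end{proof}

\subsection{Estimating the flux}
The flux is smaller than its natural size if no unit ball holds a sizeable part of the energy of a flat box. It is enough to know this on average over short time intervals.

\begin{Lemma}\label{flux}
There is an absolute constant $\theta\in(0,1)$ with the following property. Let $H\in[1,\infty]$, $P,M\ge1$ and $0<\eta,\tau\le1$. Let $u$ be classical on $[-2,0]$, with $\sup_t\|u_3\|_{L^{3,\infty}}\le M$. Suppose that for all $t\in[-1,0]$, $x\in\R^3$ and $R\ge1$,
\[
\cP(1,H,t)\le P,\qquad\int_{B_R(x)}|u(t)|^2\le PR^2,\qquad\frac1\tau\int_{t-\tau}^t\int_{B_1(x)}|u|^2\le\min(\eta P,\tau^{-2}).
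\]
Then
\[
\cJ(1,H,0)\lesssim P\big(H^{-2}+M\eta^\theta+H^{-1}\eta^\theta\sqrt P\big).
\]
\end{Lemma}

\begin{proof}
\textbf{Step 1: low frequencies.} Let $0<\delta\le1$ and $a=\min(\eta P,\tau^{-2})$. For $s\in(t-\tau,t)$, Duhamel's formula gives
\[
e^{\delta^2\Delta}u(t)=e^{(\delta^2+t-s)\Delta}u(s)-\int_s^te^{(\delta^2+t-s')\Delta}\,\mathbb P\operatorname{div}(u\otimes u)(s')\,ds',
\]
where $\mathbb P$ is the Leray projector. The heat and Oseen kernels appearing here are $\lesssim\delta^{-4}(1+|x|)^{-4}$. Averaging over $s$, we obtain
\[
\|e^{\delta^2\Delta}u(t)\|_{L^\infty}\lesssim\delta^{-4}(\sqrt a+\tau a)\lesssim\delta^{-4}\sqrt{\eta P}\qquad\text{for }t\in[-1,0].
\]

\smallskip\noindent
\textbf{Step 2: interpolation.} Take $J=(-1,0)$ and $v=e^{\delta^2\Delta}u$. Sobolev's inequality on unit cubes gives $\tn{u}{10/3}\lesssim\sqrt P$. We also have $\tn{u}{2}\le\sqrt P$ and $\tn{u-v}{2}\lesssim\delta\sqrt P$. Therefore
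\[
\tn{u}{8/3}\le\tn{u-v}{2}^{3/8}\tn{u-v}{10/3}^{5/8}+\tn{v}{2}^{3/4}\|v\|_{L^\infty}^{1/4}\lesssim\big(\delta^{3/8}+\delta^{-1}\eta^{1/8}\big)\sqrt P .
\]
Choosing $\delta=\eta^{1/11}$ gives $\tn{u}{8/3}^2\lesssim\eta^{1/15}P$.

Let $f=|u|^2+|\pi|$. Apply Lemma \ref{pressure} with $(m,\Lambda)=(\frac53,1)$ and with $(m,\Lambda)=(\frac43,\eta^{-1/60})$. This gives
\[
\tn{f}{5/3}\lesssim P,\qquad\tn{f}{4/3}\lesssim\eta^{1/240}P .
\]
As $\frac43<\frac{10}7<\frac53$, it follows that
\[
\tn{f|u|}{1}\le\tn{f}{10/7}\tn{u}{10/3}\lesssim\eta^\theta P^{3/2}
\]
for some absolute $\theta>0$.

Finally, split $u_3$ at the height $M\lambda$. The large part has $L^{5/2}$ norm $\lesssim M\lambda^{-1/5}$, and the small part has $L^4$ norm $\lesssim M\lambda^{1/4}$. Hence
\[
\tn{fu_3}{1}\lesssim MP\big(\lambda^{-1/5}+\lambda^{1/4}\eta^{1/240}\big).
\]
Take $\lambda=\eta^{-1/120}$, and decrease $\theta$ if necessary.
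\end{proof}

\section{A bound on one component in $L^{3,\infty}$}

We prove Theorem \ref{thmB}, and we may assume $M\ge1$. Let $r_*=\frac1{100}$. Part (a) follows from a stronger statement about slabs.

\begin{Proposition}\label{subpower}
Assume \eqref{hypB}. For every $\epsilon\in(0,1)$ there is a constant $A_\epsilon$, depending on $u$, such that
\[
\cP(r,\infty,t)\le A_\epsilon r^{-\epsilon}\qquad\text{for }0<r\le r_*\text{ and }-\tfrac34\le t<0 .
\]
\end{Proposition}

\begin{proof}
By smoothness and the energy inequality, we may choose $P_0\ge1$ such that $\|u(t)\|_{L^2}^2\le r_*P_0$, and such that $\cP(r,\infty,t)\le P_0$ in the stated range whenever $t\le-\frac12$ or $r\ge r_*/4$.

Let $K\ge2$ be a constant to be fixed below. For $t_1\in(-\frac12,0)$, set
\[
A=\sup\big\{r^\epsilon\cP(r,\infty,t):\ r\le r_*,\ -\tfrac34\le t\le t_1\big\}<\infty .
\]
We bound $A$ independently of $t_1$, so we may assume that $A\ge P_0+M^4K^{10}$. For $t\in[-\frac34,t_1]$ and \emph{every} $r>0$ we then have
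\begin{equation}\label{allscales}
\frac1r\int_{S_{r,\infty}(x)}|u(t)|^2\le Ar^{-\epsilon}.
\end{equation}

Fix $\rho\le r_*$ and $t\in[-\frac12,t_1]$. Translate and rescale so that $t=0$ and $\rho=1$, and let $P$ be the value of $A\rho^{-\epsilon}$ before rescaling. Apply Lemma \ref{virial} (i) with $\ell=K$ and $\tau=P^{-1/2}$, centred at any point and at any final time in $[-1,0]$. Average the result over $h\in[-K,K]$. By \eqref{allscales} at thickness $2K$, the term at height $h$ has average $\lesssim PK^{-\epsilon}$. Hence
\[
\cA\lesssim P\big(K^{-1}+K^{-\epsilon}+M^2K^4P^{-1/2}\big)\lesssim K^{-\epsilon}P .
\]
For $K$ large, Lemma \ref{flux} therefore applies with $H=\infty$ and $\eta=CK^{-\epsilon}\le1$. In the original variables it gives
\[
\cJ(\rho,\infty,t)\lesssim MK^{-\epsilon\theta}A\rho^{-\epsilon}.
\]

Now Lemma \ref{planar} with $\rho_1=r_*/4$ shows that, for $r\le r_*/4$,
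\[
\cP(r,\infty,t)\le CP_0+C\epsilon^{-1}MK^{-\epsilon\theta}Ar^{-\epsilon}.
\]
Choose $K=K(M,\epsilon)$ so large that $C\epsilon^{-1}MK^{-\epsilon\theta}\le\frac12$. Then $A\le CP_0+A/2$, so $A\le2CP_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} (b)]
Let $0<\epsilon\le1/(2C_*)$ and $E=r^{-\epsilon}$. Use Proposition \ref{subpower} with exponent $\epsilon/2$, together with the energy inequality at scales above $r_*$. For all small $r$, they show that Corollary \ref{count} applies at $t=0$.

At a singular point, the conclusion $|u|\le E^{C_*}/r$ fails. Hence $\sigma(0)$ is covered by at most $CM^3r^{-9C_*\epsilon}$ balls of radius $4r^{1-C_*\epsilon}$. Its upper box-counting dimension is thus at most $18C_*\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

\section{Type-I bounds and the number of singular points}

\subsection{A self-improving estimate}
Let $\theta$ be the constant of Lemma \ref{flux}, and put
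\[
\beta=\frac\theta{20},\qquad\kappa=\frac\beta{100},\qquad\gamma=\frac{\kappa}{N_1+1},\qquad q_0=\frac1{1-\gamma}.
\]
Here $N_1$ is the absolute constant found in Step 1 below, which depends only on $C_*$. We study the quantity
\[
\mathcal E(r,H,t)=(r/H)^\kappa\,\cP(r,H,t),\qquad r\le H<\infty .
\]
The factor $(r/H)^\kappa$ is needed because even a self-similar singularity makes $\cP(r,H,t)$ grow logarithmically in $H/r$.

\begin{Proposition}\label{improve}
There is an absolute constant $N$ with the following property. Let $M\ge1$ and $E\ge NM^N$. Let $u$ be classical on $[t_1-2r_0^2,t_1]$, with $\|u_3\|_{\dot B^{-1+3/q_0}_{q_0,\infty}}\le M$ on this interval. Suppose that
\begin{equation}\label{apriori}
\mathcal E(r,H,t)\le E\qquad\text{for all }r\le r_0,\ H\ge r\text{ and }t\in[t_1-r_0^2,t_1].
\end{equation}
Then $\mathcal E(r,H,t_1)\le E/2$ whenever $r\le H\le E^{-N}r_0$.
\end{Proposition}

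\begin{proof}
Every thickness used below is at most $E^{C}H$, and every time lies within $(E^CH)^2$ of $t_1$, with $C$ absolute. So \eqref{apriori} is available throughout if $N$ is large. Covering a ball by slabs, \eqref{apriori} gives
\begin{equation}\label{balls}
\int_{B_R(x)}|u(t)|^2\lesssim E\max(R,R^2/\rho)\qquad\text{for all }R>0\text{ and }\rho\le r_0 .
\end{equation}

\smallskip\noindent
\textbf{Step 1: a quiet height on every vertical line.} Rescale any of the scales in use to $1$, and translate any given point of space-time to the origin. Let $E'=CE$ be the constant in \eqref{balls}. Apply Corollary \ref{count}, with $E'$ in place of $E$ and with $r=4E'^{C_*}$, to equally spaced points on the $x_3$-axis.

Since $M\le E$, we find a height $h$ such that
\[
|h|\le\ell:=E^{N_1},\qquad |u|\le1\ \text{ on }S_{2,2E}(he_3)\times(-1,0),
\]
with $N_1$ absolute. With this $h$ and any $K\le E$, the term at height $h$ in Lemma \ref{virial} is $\lesssim K^2$. The choice of $\gamma$ gives $(\ell/\vartheta^2)^\gamma\le E^\kappa$ whenever $\vartheta\ge E^{-1/2}$.

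\smallskip\noindent
\textbf{Step 2: the flux is small.} Rescale a scale $\rho\le H$ to $1$. Apply Lemma \ref{virial} (ii) with
\[
\vartheta=1,\qquad\tau=E^{-1/2},\qquad K=E^{1/10},\qquad P=EK^\kappa .
\]
At every point and every relevant time, we get
\[
\cA\lesssim E^{0.91}+E^{0.2}+M^2E^{0.82}.
\]
Hence $\cA\le E^{19/20}$ when $N$ is large. By \eqref{apriori} and \eqref{balls}, Lemma \ref{flux} now applies with $\eta=E^{-1/20}$ and $P=CE(H/\rho)^\kappa$. In the original variables it gives
\[
\cJ(\rho,H,t_1)\lesssim E\Big(\frac H\rho\Big)^\kappa\bigg[\frac{\rho^2}{H^2}+ME^{-\beta}+E^{\frac12-\beta}\Big(\frac\rho H\Big)^{1-\kappa/2}\bigg].
\]

Let $V=E^{(1-\beta)/2}$. For $\rho\le4H/V$, the bracket is $\lesssim ME^{-\beta/4}$. Summing over $\rho=2^kr\le4H/V$, we obtain
\begin{equation}\label{fluxsum}
\sum_\rho\cJ(\rho,H,t_1)\lesssim ME^{1-\beta/4}(H/r)^\kappa .
\end{equation}

\smallskip\noindent
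\textbf{Step 3: the energy at thickness $H/V$ is small.} Rescale $H$ to $1$. Apply Lemma \ref{virial} (ii) with
\[
\vartheta=1/V,\qquad\tau=2/V^2,\qquad K=E^{\beta/16},\qquad P=E^{1+\kappa}\ge E(KV)^\kappa .
\]
This gives
\[
\cA\lesssim E^{1+\kappa-\beta/16}+E^{\beta/8}+M^2E^{3\beta/16+\kappa}\big(E^{1-\beta}+E^{1-\beta/2+\kappa}\big)\lesssim M^2E^{1-\beta/20}.
\]
Here it is essential that $V$ is smaller than $\sqrt E$ by a power of $E$. Step 2 is what allows such a $V$. In the original variables, with $\rho_1=H/V$, the estimate reads
\begin{equation}\label{initial}
\sup_x\frac1{\rho_1^3}\int_{t_1-2\rho_1^2}^{t_1}\int_{S_{\rho_1,H}(x)}|u|^2\lesssim M^2E^{1-\beta/20}.
\end{equation}

\smallskip\noindent
\textbf{Step 4: conclusion.} If $H\ge Vr$, then Lemma \ref{planar} with \eqref{fluxsum} and \eqref{initial} gives
\[
\mathcal E(r,H,t_1)\lesssim M^2E^{1-\beta/20}.
\]
If $r\le H<Vr$, we apply the same argument with $Vr$ in place of $H$ and use $\cP(r,H,t_1)\le\cP(r,Vr,t_1)$. This costs a factor $V^\kappa\le E^{\kappa/2}$. In both cases
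\[
\mathcal E(r,H,t_1)\le CM^2E^{1-\beta/25},
\]
which is at most $E/2$ when $N$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
By the Besov embeddings we may take $q=q_0$, and \eqref{hypB} holds with $CM$ in place of $M$. Put $E_0=N(1+M)^N$, where we may assume $N\ge2$.

\smallskip\noindent
\textbf{Step 1: a large value forces a larger one.} We claim that there is $r_1\in(0,r_*^2)$, depending on $u$, with the following property.
\begin{equation}\label{star}
\begin{gathered}
\text{If }r\le r_1,\ t\in[-\tfrac12,0),\ E\ge E_0\text{ and }\mathcal E(r,H,t)>E/2,\text{ then}\\
\mathcal E(r',H',t')>E\ \text{ for some }r'\le\sqrt r,\ H'\ge r'\text{ and }t'\in[t-r,t].
\end{gathered}
\end{equation}
Indeed, Proposition \ref{subpower} gives
\[
1\le\frac E2<\Big(\frac rH\Big)^\kappa A_\epsilon r^{-\epsilon}.
\]
Hence $E\le2A_\epsilon r^{-\epsilon}$ and $H\le r(A_\epsilon r^{-\epsilon})^{1/\kappa}$. Take $\epsilon=\frac14(N+1/\kappa)^{-1}$. Then $E^NH\le\sqrt r$ for all sufficiently small $r$. So \eqref{star} is the contrapositive of Proposition \ref{improve}, with $r_0=\sqrt r$.

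\smallskip\noindent
\textbf{Step 2: the Type-I bound.} For $t_1\in(-\frac12,0)$, let $E(t_1)$ be the supremum of $\mathcal E(r,H,t)$ over $r\le r_*$, $H\ge r$ and $t\in[-\frac34,t_1]$. It is finite by smoothness. On the part of this range where $r\ge r_1$ or $t\le-\frac12$, the function $\mathcal E$ is bounded by some constant $E_1$ that does not depend on $t_1$.

If $E(t_1)>\max(E_0,2E_1)$, then \eqref{star} with $E=E(t_1)$ produces a value larger than the supremum. This is impossible, so $E(t_1)\le\max(E_0,2E_1)$ for all $t_1<0$. In particular,
\[
E^*:=\limsup_{r\downarrow0,\ t\uparrow0}\ \sup_{H\ge r}\mathcal E(r,H,t)<\infty .
\]

Suppose that $E^*>E_0$. Apply \eqref{star} with $E=\frac32E^*$ along a sequence realising $E^*$. We obtain a sequence with $r'\to0$, $t'\to0$ and $\mathcal E>\frac32E^*$, which contradicts the definition of $E^*$. Thus $E^*\le E_0$. Taking $H=r$ proves (a).

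\smallskip\noindent
\textbf{Step 3: counting the singular points.} Let $x_1,\dots,x_n$ be distinct points of $\sigma(0)$. By Step 2 and \eqref{balls}, Corollary \ref{count} applies at $t=0$ with $E=CE_0$, for every sufficiently small $r$. Take $r$ so small that the points are also at mutual distance at least $4E^{C_*}r$.

The solution is unbounded on every $Q_r(x_i,0)$, so
\[
n\le CM^3E_0^{9C_*}.
\]
This proves (b). For $M$ below an absolute constant, the right-hand side is less than $1$. Since $\sigma(0)\neq\emptyset$, this proves (c). \qed

\end{document}
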